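\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Griffiths' conjecture in rank three]{Griffiths' conjecture on the positivity of Chern--Weil forms in rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

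\begin{abstract}
We prove that all the Schur forms of a Griffiths semipositive vector bundle of rank at most $3$ are weakly positive, over a complex manifold of any dimension. This settles the weak form of Griffiths' conjecture on Chern--Weil forms in these ranks; the conjecture is known to fail from rank $9$ on. In arbitrary rank, we obtain the weak positivity of the Schur forms whose partition has parts at most $3$, and of every power of the second Chern form. The proof encodes the curvature in a hyperbolic polynomial and shows that the heat flow of the group $U(3)$ preserves hyperbolicity with respect to the cone of positive definite matrices.
\end{abstract}

\maketitle

\section*{Introduction}

Consider a Hermitian holomorphic vector bundle $(E,h)$ of rank $r$ on an $n$-dimensional complex manifold $X$, with Chern curvature $\Theta(E,h)$. Its Chern forms are given by
\[
\det\Bigl(\operatorname{Id}_E+t\,\frac{i}{2\pi}\Theta(E,h)\Bigr)=\sum_{j=0}^r c_j(E,h)\,t^j ,
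\]
and each partition $\sigma=(\sigma_1\ge\sigma_2\ge\cdots)$ of an integer $k$, with $\sigma_1\le r$, gives a \emph{Schur form}
\[
S_\sigma(E,h)=\det\bigl(c_{\sigma_i+j-i}(E,h)\bigr)_{1\le i,j\le k}
\]
of bidegree $(k,k)$. One says that $(E,h)$ is \emph{Griffiths semipositive} if the inequality $\langle\Theta(E,h)(\xi,\bar\xi)v,v\rangle_h\ge0$ holds for all tangent vectors $\xi$ and all $v\in E$, and \emph{Griffiths positive} if it is strict for $\xi,v\neq0$. Throughout the paper a real $(k,k)$-form is called \emph{positive} if it restricts to a non-negative volume form on every complex $k$-plane. This notion is also known as weak positivity.

Fulton and Lazarsfeld \cite{FL83} showed that the Schur classes of an ample vector bundle are numerically positive, and that the Schur polynomials generate the cone of all polynomials with this property. The corresponding pointwise problem goes back to \cite[p.~247]{Gri69}. In the formulation of \cite{Fin22,Fag22b,Wan26}, which we adopt, \emph{Griffiths' conjecture} predicts that the Schur forms of a Griffiths semipositive bundle are positive.

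The prediction is correct under stronger curvature assumptions \cite{Li21,Fin22,Wan24}. Under Griffiths' own assumption, progress has come one form or one family at a time. Griffiths treated $c_2$ in rank $2$. Guler \cite{Gul12} treated the signed Segre forms, and further push-forwards from flag bundles were handled in \cite{DF22,Fag22b}. Fagioli \cite{Fag22a}, whose note is our starting point, proved the positivity of $c_2$ in any rank and took up the case of rank $3$, where he obtained $c_1c_2-c_3$. Wan \cite{Wan26} then proved the positivity of $c_3$, and with it the conjecture for bundles of rank $3$ over threefolds. On the other hand, Du \cite{Du26} has recently shown that the conjecture is false in every rank $r\ge9$.

What remains is to find the ranks in which the conjecture is true. Each rank $r\ge2$ involves infinitely many inequalities as the dimension grows, and we are not aware of any such rank for which all of them are established in the literature. Our main result does this up to rank $3$.

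\begin{thm}\label{thm:main}
Let $(E,h)$ be a Griffiths semipositive vector bundle of rank $r$ over a complex manifold of dimension $n$, and let $\sigma$ be a partition of $k\le n$ with $\sigma_1\le\min\{r,3\}$. Then $S_\sigma(E,h)$ is a positive $(k,k)$-form. It is strictly positive if $(E,h)$ is Griffiths positive.

In particular, Griffiths' conjecture holds for bundles of rank at most $3$, in every dimension.
\end{thm}

For example, in rank $3$ every monomial in the Chern forms is positive. The inequalities $c_1^3\ge c_1c_2\ge c_3$ of \cite{Fag22a} extend to all degrees (Corollary~\ref{cor:ineq}); in degree $6$ one gets, among others,
\[
c_1^6\ \ge\ c_1^4c_2\ \ge\ c_1^2c_2^2\ \ge\ c_2^3\ \ge\ c_1c_2c_3\ \ge\ c_3^2\ \ge\ 0 .
\]

The difficulty in high degree is that a product of positive forms need not be positive. B{\l}ocki and Pli\'s \cite{BP13} showed that the square of a positive $(2,2)$-form is positive, but that this fails for $(3,3)$-forms. The unknown sign of the higher powers of $c_2$ is singled out in \cite[\S2]{Fag22a} as an obstacle to the push-forward method. Our second result determines this sign, with no restriction on the rank.

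\begin{thm}\label{thm:c2}
Let $(E,h)$ be a Griffiths semipositive vector bundle of any rank over a complex manifold. Then $c_2(E,h)^{\wedge m}$ is positive for every $m\ge1$.
\end{thm}

Here is the idea of the proof of Theorem~\ref{thm:main}. On a $k$-plane, the curvature of a bundle of rank $3$ is a positive linear map $\Phi$ from $3\times3$ matrices to $k\times k$ matrices; this is Finski's point of view \cite{Fin22}. The polynomial $p=\det\Phi$ is hyperbolic with respect to every positive definite matrix. The problem reduces to showing that, for such a polynomial of degree $3m$,
\[
\int_{U(3)}p(g)\,(\det g)^{-m}\,dg\ \ge\ 0 .
\]
This mean value is the limit of the heat flow of $U(3)$ applied to $p/\det^m$, so it is enough to prove that the heat flow preserves hyperbolicity. We do so by a maximum principle, which leads to an inequality for a Lorentzian quadratic form at each real singular point of $\{p=0\}$. The inequality holds at indefinite Hermitian matrices having only one negative, or only one positive, eigenvalue. In size $3$ every indefinite matrix is of this kind.

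Several ingredients have precedents. Du \cite{Du26} writes the top Chern form as $\det(\partial)\det\Phi$. Gurvits \cite{Gur08} proved inequalities for mixed discriminants by working with all stable polynomials. In one variable, the preservation of real zeros by heat-type flows is classical (see for instance \cite{dB50}), and the localization of a hyperbolic polynomial at a singular point comes from \cite{ABG70}.

Section~\ref{sec:prelim} collects the background and Section~\ref{sec:proofs} contains the proofs. In Section~\ref{sec:final} we compare the results with earlier ones and explain what happens to the method in rank $4$.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Positive forms}
A real $(k,k)$-form is \emph{strictly positive} if its restriction to every complex $k$-plane is a non-zero positive volume form. We write $u\ge v$ if $u-v$ is positive. The product of a positive form and a positive $(1,1)$-form is positive \cite[\S III.1]{Dem12}.

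Let $R=(R_{\alpha\beta})$ be an $r\times r$ matrix of $(1,1)$-forms on a complex vector space, with $\overline{R_{\alpha\beta}}=R_{\beta\alpha}$. For a complex matrix $Z=(z_{\alpha\beta})$ we put
\[
R(Z)=\sum_{\alpha,\beta}z_{\alpha\beta}R_{\alpha\beta}.
\]
We call $R$ \emph{Griffiths semipositive} if $R(Z)\ge0$ for every positive semidefinite $Z$. It suffices to test matrices of rank one. Hence $(E,h)$ is Griffiths semipositive exactly when the matrix of $\frac{i}{2\pi}\Theta(E,h)$ in a unitary frame is so at each point. The property is preserved by unitary conjugation, by passing to a principal submatrix, and by adding zero rows and columns. The entries of $R$ commute, so $R$ can be substituted in any polynomial identity between matrix entries.

\subsection{Schur forms and characters}
The representation theory used here can be found in \cite{GW09,Mac95}. For a partition $\lambda$ with at most $r$ parts, let $V_\lambda$ be the irreducible polynomial representation of $GL_r(\C)$ of highest weight $\lambda$. We denote its dimension by $d_\lambda(r)$ and its character by $\chi_\lambda$, or by $\chi_\lambda^{(r)}$ if the size matters. If $\lambda$ is conjugate to $\sigma$, then $\lambda$ has $\sigma_1$ parts, and the dual Jacobi--Trudi identity reads
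\begin{equation}\label{eq:JT}
S_\sigma(E,h)=\chi_\lambda\Bigl(\frac{i}{2\pi}\Theta(E,h)\Bigr).
\end{equation}

The space of complex homogeneous polynomials of degree $k$ on $r\times r$ matrices is the direct sum, over $|\lambda|=k$, of the spaces $\cP_\lambda$ of matrix coefficients of $V_\lambda$. These are irreducible and pairwise non-isomorphic under $U(r)\times U(r)$, and $\cP_{(m,\dots,m)}$ is spanned by $\det^m$. All Haar measures below have mass one. We write $\partial$ for the matrix $(\partial/\partial z_{\alpha\beta})$.

\begin{lem}\label{lem:fischer}
There is a constant $\kappa_\lambda>0$ such that
\[
\chi_\lambda(\partial)p=\kappa_\lambda\int_{U(r)}p(g)\,\overline{\chi_\lambda(g)}\,dg
\]
for every homogeneous polynomial $p$ of degree $|\lambda|$.
\end{lem}

\begin{proof}
The Fischer product $(p,f)\mapsto\bar f(\partial)p$ and the product of $L^2(U(r))$ are both invariant under $U(r)\times U(r)$. By Schur's lemma the spaces $\cP_\lambda$ are mutually orthogonal for both, and the two products are proportional on each $\cP_\lambda$. Take $f=\chi_\lambda$, which has real coefficients.
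\end{proof}

Let $\Delta_j$ be the leading principal minor of order $j$. The polynomial $\Delta_\lambda=\prod_j\Delta_j^{\lambda_j-\lambda_{j+1}}$ is the diagonal matrix coefficient of a unit highest weight vector of $V_\lambda$. Schur's lemma therefore gives
\begin{equation}\label{eq:average}
\chi_\lambda(Z)=d_\lambda(r)\int_{U(r)}\Delta_\lambda(gZg^{-1})\,dg .
\end{equation}
Suppose that $r\ge3$ and that $\lambda$ has at most $3$ parts. Then $\Delta_\lambda(Z)$ depends only on the leading $3\times3$ block $Z_{[3]}$ of $Z$. Averaging first over $U(3)\subset U(r)$ in \eqref{eq:average}, we find
\begin{equation}\label{eq:block}
\chi^{(r)}_\lambda(Z)=\frac{d_\lambda(r)}{d_\lambda(3)}\int_{U(r)}\chi^{(3)}_\lambda\bigl((gZg^{-1})_{[3]}\bigr)\,dg .
\end{equation}

We shall also use the expansion
\begin{equation}\label{eq:twist}
\chi_\lambda(Z+tI)=\sum_{\mu\subseteq\lambda}b_{\lambda\mu}\,t^{|\lambda|-|\mu|}\chi_\mu(Z),\qquad b_{\lambda\mu}\ge0,\quad b_{\lambda\emptyset}=d_\lambda(r).
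\end{equation}
Here the $b_{\lambda\mu}$ are binomial determinants \cite[\S I.3, Example~10]{Mac95}, which are non-negative by \cite{GV85}.

\subsection{Stable polynomials}\label{sec:stable}
Let $W$ be a finite-dimensional real vector space. Let $K\subset W$ be a closed convex cone which contains no line and has non-empty interior. Fix $e\in\inte K$, and let $\cT=W+i\inte K$ be the tube over $K$. We denote by $\cP_k(W)$ the space of real homogeneous polynomials of degree $k$ on $W$.

\begin{defn}[cf.\ \cite{JT18}]
A polynomial $p\in\cP_k(W)$ is \emph{stable} if it has no zero in $\cT$ and $p(e)>0$. The set of stable polynomials of degree $k$ is denoted by $\cS_k$.
\end{defn}

A stable polynomial is positive on $\inte K$, since $p(iy)=i^kp(y)$. Products of stable polynomials are stable. Moreover $\partial_e\cS_k\subset\cS_{k-1}$: for $z\in\cT$ the roots of $t\mapsto p(z+te)$ lie in the open lower half-plane, and by the Gauss--Lucas theorem so do the roots of its derivative. We shall often use Hurwitz's theorem, by which a non-zero limit of polynomials of bounded degree without zeros in $\cT$ has no zero in $\cT$.

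A polynomial $p\in\cP_k(W)$ is \emph{hyperbolic} if $p(e)\ne0$ and $t\mapsto p(x+te)$ has only real roots for each $x\in W$. It is \emph{strictly hyperbolic} if in addition these roots are simple whenever $x\notin\R e$. Stable polynomials are clearly hyperbolic. We need two classical theorems.
\begin{itemize}
\item (G{\aa}rding \cite{Gar59}) If $p$ is hyperbolic, the connected component $\Gamma(p)$ of $e$ in $\{p\neq0\}\subset W$ is a convex cone, and $p$ has no zero in $W+i\,\Gamma(p)$.
\item (Nuij \cite{Nui68}) The strictly hyperbolic polynomials form an open subset of $\cP_k(W)$, whose closure contains all hyperbolic polynomials.
\end{itemize}

Let $\cS_k^\circ$ be the set of strictly hyperbolic $p\in\cP_k(W)$ which are positive on $K\setminus\{0\}$.

\begin{lem}\label{lem:dense}
The set $\cS_k^\circ$ is open in $\cP_k(W)$, and it is a dense subset of $\cS_k$.
\end{lem}

\begin{proof}
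Openness follows from Nuij's theorem, and the inclusion $\cS_k^\circ\subset\cS_k$ from G{\aa}rding's. Let $p\in\cS_k$ and let $\ell$ be a linear form which is positive on $K\setminus\{0\}$. For $\eps>0$ the map $x\mapsto x+\eps\ell(x)e$ sends $K\setminus\{0\}$ into $\inte K$. Thus
\begin{equation}\label{eq:perturb}
x\longmapsto p\bigl(x+\eps\ell(x)e\bigr)
\end{equation}
is stable and positive on $K\setminus\{0\}$. Every strictly hyperbolic polynomial close enough to it lies in $\cS_k^\circ$.
\end{proof}

For $B\in\cS_2$ we also write $B(\cdot,\cdot)$ for the symmetric bilinear form with $B(x,x)=B(x)$. This form has only one positive square:
\begin{equation}\label{eq:lorentz}
B(a)>0\ \text{ and }\ B(a,b)=0\quad\Longrightarrow\quad B(b)\le0 .
\end{equation}
Otherwise $B$ would be positive definite on a plane. That plane would contain some $x\neq0$ with $B(x,e)=0$, and $B(x+te)=B(x)+t^2B(e)$ would have non-real roots.

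\begin{ex}\label{ex:det}
Let $\Phi$ be a linear map from $W$ to the space $\Herm_k$ of Hermitian $k\times k$ matrices, with $\Phi(x)\ge0$ for $x\in K$. Then $\det\Phi$ is either zero or stable. Indeed, if $\Phi(e)$ is singular, its kernel is annihilated by every $\Phi(x)$, because $ce\pm x\in K$ for large $c$. If not, $\Phi(y)$ is positive definite for $y\in\inte K$, and so $\Phi(x)+i\Phi(y)$ is invertible for all $x\in W$.
\end{ex}

On $W=\Herm_r$ we always take for $K$ the cone of positive semidefinite matrices, and $e=I$. The complexification of $W$ is the space of all complex $r\times r$ matrices. By Example~\ref{ex:det}, the polynomials $Z\mapsto\Delta_\lambda(gZg^{-1})$ with $g\in U(r)$ are stable.

The link with characteristic forms is the following.

\begin{lem}\label{lem:dictionary}
Let $R$ be a Griffiths semipositive $r\times r$ matrix of $(1,1)$-forms on $\C^k$, and let $dV=\bigwedge_a i\,dw_a\wedge d\bar w_a$. Write $R(Z)=i\sum_{a,b}\Phi(Z)_{ab}\,dw_a\wedge d\bar w_b$. Then $p=\det\Phi$ is zero or stable on $\Herm_r$, and
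\[
P(R)=\bigl(P(\partial)p\bigr)\,dV
\]
for every homogeneous polynomial $P$ of degree $k$ in the matrix entries.
\end{lem}

\begin{proof}
The first assertion is Example~\ref{ex:det}. For the second, apply $P(\partial)$ to both sides of $R(Z)^{\wedge k}/k!=p(Z)\,dV$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{A maximum principle for stability}
We keep the general setting of Section~\ref{sec:stable}. Let $\tau\colon W\to\operatorname{Sym}^2W$ be a homogeneous quadratic map. Writing $\tau(x)=\sum_ja_j\otimes b_j$ at a given point $x$, we put
\[
(D_\tau p)(x)=\sum_j(\partial_{a_j}\partial_{b_j}p)(x),\qquad B[\tau(x)]=\sum_jB(a_j,b_j),
\]
for a polynomial $p$ and a quadratic form $B$. The operator $D_\tau$ is an endomorphism of each finite-dimensional space $\cP_k(W)$.

\begin{prop}\label{prop:max}
Assume that:
\begin{enumerate}[\upshape(a)]
\item $K$ is generated, as a convex cone, by a compact set $\Sigma\subset K\setminus\{0\}$ on which $\tau(x)=x\otimes x$;
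\item $B[\tau(x)]\ge0$ for all $x\notin K\cup(-K)$ and all $B\in\cS_2$ with $B(x,\cdot)=0$.
\end{enumerate}
Then $\exp(-tD_\tau)$ maps $\cS_k$ into itself for all $k$ and all $t\ge0$.
\end{prop}

\begin{proof}
We may assume $k\ge2$, since $D_\tau=0$ in lower degrees. Choose a Euclidean norm on $W$, and for $\eps\ge0$ put
\[
\tau_\eps(x)=\tau(x)+\eps|x|^2\,e\otimes e,\qquad D_\eps=D_{\tau_\eps}.
\]
Fix $p\in\cS_k^\circ$ and $t_1>0$. We claim that for all small $\eps>0$
\begin{equation}\label{eq:claim}
p_t:=\exp(-tD_\eps)p\in\cS_k^\circ\qquad\text{for }0\le t\le t_1 .
\end{equation}
The proposition follows from this. Indeed, letting $\eps\to0$ and using Lemma~\ref{lem:dense}, we see that $\exp(-t_1D_\tau)$ maps $\cS_k$ into its closure. By Hurwitz's theorem this closure is $\cS_k\cup\{0\}$, and $\exp(-t_1D_\tau)$ is invertible.

By (a) and Euler's identity, $D_0f=k(k-1)f$ on $\Sigma$ for every $f\in\cP_k(W)$. So for $\eps=0$ we have $p_t=\exp(-tk(k-1))\,p>0$ on $\Sigma$. By compactness, for all small $\eps>0$,
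\begin{equation}\label{eq:sigma}
p_t>0\ \text{ on }\Sigma\qquad\text{for }0\le t\le t_1 .
\end{equation}
Fix such an $\eps$ and suppose that \eqref{eq:claim} fails. Since $\cS_k^\circ$ is open, there is a first time $s\in(0,t_1]$ with $p_s\notin\cS_k^\circ$.

\smallskip
\emph{Step 1: a singular point appears.} The polynomial $p_s$ is a non-zero limit of stable polynomials, so it is stable. Hence $K$ lies in the closure of $\Gamma(p_s)$. As $\Gamma(p_s)$ is relatively closed in $\{p_s\neq0\}$, it follows from \eqref{eq:sigma} that $\Sigma\subset\Gamma(p_s)$. By convexity $K\setminus\{0\}\subset\Gamma(p_s)$, so $p_s$ is positive on $K\setminus\{0\}$. Therefore $p_s$ is not strictly hyperbolic, and there is a point $x\neq0$ with
\[
p_s(x)=\partial_ep_s(x)=0 .
\]
Necessarily $x\notin K\cup(-K)$.

\smallskip
\emph{Step 2: localization.} Let $f$ be the non-zero homogeneous part of lowest degree of $y\mapsto p_s(x+y)$, and let $\nu\ge1$ be its degree. Thus
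\[
f(y)=\lim_{\delta\to0^+}\delta^{-\nu}p_s(x+\delta y).
\]
By Hurwitz's theorem $f$ has no zero in $\cT$. In particular $f(e)\neq0$ and $f/f(e)\in\cS_\nu$. Since $\partial_ep_s(x)=0$, we have $\nu\ge2$. Comparing the terms of degree $\nu-1$ in $y$ in Euler's identity for $p_s$ at $x+y$, we get $\partial_xf=0$. Hence
\[
B=\partial_e^{\nu-2}f/f(e)
\]
belongs to $\cS_2$ and satisfies $B(x,\cdot)=0$.

Let $A_0$ be the second order operator with the constant coefficient tensor $\tau_\eps(x)$. The polynomial $A_0f$ is homogeneous of degree $\nu-2$, and (b) gives
\begin{equation}\label{eq:positive}
(\nu-2)!\,\frac{(A_0f)(e)}{f(e)}=A_0B=2B[\tau(x)]+2\eps|x|^2B(e)>0 .
\end{equation}

\smallskip
\emph{Step 3: parabolic rescaling.} For $0<\delta<\sqrt s$ set
\[
F_\delta(y)=\delta^{-\nu}p_{s-\delta^2}(x+\delta y).
\]
This polynomial has no zero in $\cT$. The substitution $y\mapsto x+\delta y$ turns $\delta^2D_\eps$ into the second order operator $A_\delta$, in the variable $y$, with coefficient tensor $\tau_\eps(x+\delta y)$. These operators preserve the space of polynomials of degree at most $k$, on which $A_\delta\to A_0$ as $\delta\to0$. Since $p_{s-\delta^2}=\exp(\delta^2D_\eps)p_s$, we obtain
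\[
F_\delta=\exp(A_\delta)\bigl(\delta^{-\nu}p_s(x+\delta\,\cdot\,)\bigr)\ \longrightarrow\ F:=\exp(A_0)f .
\]
The limit is non-zero, so it has no zero in $\cT$. Consequently the real polynomial
\[
F(ze)=f(e)z^\nu+(A_0f)(e)z^{\nu-2}+\tfrac12(A_0^2f)(e)z^{\nu-4}+\cdots
\]
has only real roots. The sum of their squares is $-2(A_0f)(e)/f(e)$, which is negative by \eqref{eq:positive}. This contradiction proves \eqref{eq:claim}.
\end{proof}

\subsection{The heat flow of the unitary group}
Now let $W=\Herm_r$. Denote the matrix units by $M_{\alpha\beta}$, and let $\Pi=\sum M_{\alpha\beta}\otimes M_{\beta\alpha}$ be the operator which exchanges the factors of $\C^r\otimes\C^r$. We take
\begin{equation}\label{eq:tau}
\tau(Z)=\Pi\,(Z\otimes Z)=\sum_{\alpha,\beta}M_{\alpha\beta}Z\otimes M_{\beta\alpha}Z,\qquad D=D_\tau .
\end{equation}
If $Z$ is Hermitian, then $\tau(Z)$ is a Hermitian operator commuting with $\Pi$, that is, an element of $\operatorname{Sym}^2W$. For $v\in\C^r$ and $g\in GL_r(\C)$ we have
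\begin{equation}\label{eq:equiv}
\tau(vv^*)=vv^*\otimes vv^*,\qquad \tau(gZg^*)=(g\otimes g)\,\tau(Z)\,(g\otimes g)^* .
\end{equation}
The first identity is condition (a) of Proposition~\ref{prop:max}, with $\Sigma=\{vv^*:|v|=1\}$. The next lemma deals with condition (b).

\begin{lem}\label{lem:key}
Let $Z\in\Herm_r$ have exactly one negative eigenvalue and $a\ge1$ positive eigenvalues, counted with multiplicity. If $B\in\cS_2$ and $B(Z,\cdot)=0$, then $B[\tau(Z)]\ge0$.
\end{lem}

\begin{proof}
Since $Z$ is indefinite, there is a positive definite matrix $A$ with $\tr(AZ)=0$. The perturbation \eqref{eq:perturb} with $\ell=\tr(A\,\cdot\,)$ preserves the hypotheses on $B$. By continuity we may thus assume that $B(vv^*)\ge c|v|^4$ for some $c>0$.

By \eqref{eq:equiv} the statement is invariant under $Z\mapsto gZg^*$, so we may take $Z=\diag(-1,1,\dots,1,0,\dots,0)$. Then $\tau(Z)$ involves only the leading block of size $a+1$, and from now on we work in this block. Let $b_0,\dots,b_a$ be the standard basis of $\C^{a+1}$. We have
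\[
Z=P-M_{00},\qquad P=M_{11}+\dots+M_{aa}.
\]

The function $v\mapsto B(vv^*)$ attains a minimum on the hyperboloid $\{v^*Zv=-1\}$. The group $U(1,a)=\{g:gZg^*=Z\}$ acts transitively on this hyperboloid. For $g$ in this group, replacing $B$ by $Y\mapsto B(gYg^*)$ changes neither the hypotheses nor the number $B[\tau(Z)]$. We may therefore assume that the minimum is attained at $b_0$.

Let $u$ be a unit vector orthogonal to $b_0$. Differentiating at $t=0$ along the curve $v=(\cosh t)b_0+(\sinh t)u$, we get $B(M_{00},ub_0^*+b_0u^*)=0$. As $B(M_{00})>0$, it follows from \eqref{eq:lorentz} that $B(ub_0^*+b_0u^*)\le0$. In particular $B$ is non-positive on the matrices
\[
Y_j=M_{j0}+M_{0j},\qquad Y_j'=i(M_{j0}-M_{0j}),\qquad 1\le j\le a .
\]
Now \eqref{eq:tau} gives
\[
\tau(Z)=M_{00}\otimes M_{00}-\frac12\sum_{j=1}^a\bigl(Y_j\otimes Y_j+Y_j'\otimes Y_j'\bigr)+\tau(P).
\]
Moreover $B(M_{00})=B(P)$, because $B(Z,\cdot)=0$. Hence
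\[
B[\tau(Z)]\ \ge\ B\bigl[P\otimes P+\tau(P)\bigr].
\]
Finally, $P\otimes P+\tau(P)$ is twice the orthogonal projection onto the symmetric square of the span of $b_1,\dots,b_a$. By Schur's lemma it equals $a(a+1)\int uu^*\otimes uu^*\,du$, where $du$ is the invariant probability measure on the unit sphere of this span. So the right-hand side is $a(a+1)\int B(uu^*)\,du\ge0$.
\end{proof}

\begin{prop}\label{prop:heat}
On $\Herm_3$, the operators $\exp(-tD)$ with $t\ge0$ preserve stability.
\end{prop}

\begin{proof}
If $Z\in\Herm_3$ is indefinite, then $Z$ or $-Z$ has exactly one negative eigenvalue. Since $\tau(-Z)=\tau(Z)$, Lemma~\ref{lem:key} gives condition (b) of Proposition~\ref{prop:max}.
\end{proof}

In each degree, $D$ differs from the Casimir operator of $U(r)$ by a constant. This gives its spectrum.

\begin{lem}\label{lem:spectrum}
The operator $D$ acts on $\cP_\lambda$ as the scalar $\gamma_\lambda=\sum_j\lambda_j(\lambda_j+1-2j)$.
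\end{lem}

\begin{proof}
Let $L_{\alpha\beta}$ be the derivative along the vector field $Z\mapsto M_{\alpha\beta}Z$. Since $\sum M_{\beta\alpha}M_{\alpha\beta}=rI$, the Leibniz rule and Euler's identity give $\sum L_{\alpha\beta}L_{\beta\alpha}=D+rk$ in degree $k$. On the matrix coefficients of $V_\lambda$, the left-hand side acts by the Casimir eigenvalue $\sum_j\lambda_j(\lambda_j+r+1-2j)$.
\end{proof}

We can now prove the algebraic statement behind Theorem~\ref{thm:main}.

\begin{thm}\label{thm:algebraic}
Let $p$ be a stable polynomial of degree $k$ on $\Herm_3$, and let $\lambda$ be a partition of $k$ with at most $3$ parts. Then
\[
\int_{U(3)}p(g)\,\overline{\chi_\lambda(g)}\,dg\ \ge\ 0 .
\]
\end{thm}

\begin{proof}
Suppose first that $\lambda=(m,m,m)$, and call the integral $J(p)$. Decompose $p=\sum_\mu p_\mu$ with $p_\mu\in\cP_\mu$. By orthogonality, $p_\lambda=J(p)\det^m$. For any other partition $\mu$ of $3m$ with at most $3$ parts,
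\[
\gamma_\mu-\gamma_\lambda=\sum_{j=1}^3(\mu_j-m)^2+2(\mu_1-\mu_3)>0 .
\]
Lemma~\ref{lem:spectrum} therefore shows that
\[
J(p)=\lim_{t\to+\infty}\exp(t\gamma_\lambda)\,\bigl(\exp(-tD)p\bigr)(I).
\]
By Proposition~\ref{prop:heat} the expression under the limit is positive for every $t\ge0$. Hence $J(p)\ge0$.

For general $\lambda$, put $m=\lambda_1$ and $\mu=(m-\lambda_3,m-\lambda_2,0)$. On $U(3)$ we have $\overline{\chi_\lambda}=\chi_\mu\det^{-m}$. By \eqref{eq:average}, the integral in the statement equals
\[
d_\mu(3)\int_{U(3)}J\bigl(p\cdot\Delta_\mu(g\,\cdot\,g^{-1})\bigr)\,dg .
\]
Each polynomial $p\cdot\Delta_\mu(g\,\cdot\,g^{-1})$ is stable of degree $3m$, so the first case applies.
\end{proof}

\subsection{Positivity of the Schur forms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda$ be the conjugate of $\sigma$; it has at most $\min\{r,3\}$ parts. Fix a point of $X$, a unitary frame of $E$ at that point, and a complex $k$-plane in the tangent space. Let $R$ be the matrix of $\frac{i}{2\pi}\Theta(E,h)$ restricted to the plane. By \eqref{eq:JT}, it suffices to prove that $\chi_\lambda(R)\ge0$ for every Griffiths semipositive matrix $R$ of $(1,1)$-forms on $\C^k$.

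If $r=3$, then Lemmas~\ref{lem:dictionary} and~\ref{lem:fischer} give
\[
\chi_\lambda(R)=\kappa_\lambda\Bigl(\int_{U(3)}p\,\overline{\chi_\lambda}\,dg\Bigr)dV
\]
with $p$ zero or stable, and Theorem~\ref{thm:algebraic} applies. If $r<3$, we add zero rows and columns to $R$, which does not change the Chern forms. If $r>3$, we substitute $R$ in \eqref{eq:block}. Each block $(gRg^{-1})_{[3]}$ is Griffiths semipositive, so the integrand is non-negative.

Suppose now that $(E,h)$ is Griffiths positive. Then $R=R'+\omega I$, where $R'$ is Griffiths semipositive and $\omega$ is a strictly positive $(1,1)$-form. Every $\mu\subseteq\lambda$ has at most $\min\{r,3\}$ parts, so $\chi_\mu(R')$ is a positive form by what we have just proved. From \eqref{eq:twist} we conclude that
\[
\chi_\lambda(R)=\sum_{\mu\subseteq\lambda}b_{\lambda\mu}\,\omega^{\wedge(k-|\mu|)}\wedge\chi_\mu(R')\ \ge\ d_\lambda(r)\,\omega^{\wedge k}>0 .\qedhere
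\]
\end{proof}

For a partition $\mu$, write $c_\mu=c_{\mu_1}\wedge c_{\mu_2}\wedge\cdots$. Recall that $\nu$ \emph{dominates} a partition $\mu$ of the same integer if $\nu_1+\dots+\nu_j\ge\mu_1+\dots+\mu_j$ for all $j$.

\begin{cor}\label{cor:ineq}
Let $(E,h)\to X$ be Griffiths semipositive of rank at most $3$. If $\nu$ dominates $\mu$, then
\[
c_\mu(E,h)\ \ge\ c_\nu(E,h)\ \ge\ 0
\]
at every point. If $X$ is compact of dimension $|\mu|$, K\"ahler or not, the corresponding Chern numbers satisfy the same inequalities.
\end{cor}

\begin{proof}
One passes from $\mu$ to $\nu$ by a sequence of moves, each replacing two parts $a\ge b\ge1$ by $a+1$ and $b-1$. We have $c_ac_b-c_{a+1}c_{b-1}=S_{(a,b)}$. By Pieri's rule, both $c_\mu-c_\nu$ and $c_\nu$ are then non-negative combinations of Schur polynomials, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Positivity of the powers of $c_2$ in any rank}
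Here we apply Proposition~\ref{prop:max} to a Lorentz cone. Let $W=\R^{N+1}$ with $N\ge1$ and standard basis $b_0,\dots,b_N$. Put $e=b_0$ and
\[
q(x)=x_0^2-\sum_{j=1}^Nx_j^2,\qquad K=\{x_0\ge0,\ q\ge0\},\qquad \Box=\partial_0^2-\sum_{j=1}^N\partial_j^2 .
\]

\begin{prop}\label{prop:wave}
If $p$ is stable of degree $2m$ for the Lorentz cone $K$, then $\Box^mp\ge0$.
\end{prop}

\begin{proof}
Let $q^\vee=b_0\otimes b_0-\sum_{j\ge1}b_j\otimes b_j$. We first check that $B[q^\vee]\ge0$ for every $B\in\cS_2$. By \eqref{eq:perturb} we may assume that $B$ is positive on $K\setminus\{0\}$. Then $B$ attains a minimum on $\{q=1\}\cap K$. After a Lorentz transformation preserving $K$, which fixes $q^\vee$, the minimum is at $b_0$. Thus $B(b_0,b_j)=0$ for $j\ge1$, and \eqref{eq:lorentz} gives $B(b_j)\le0$. So $B[q^\vee]\ge B(b_0)>0$.

Now take $\tau(x)=x\otimes x-q(x)q^\vee$. Condition (a) of Proposition~\ref{prop:max} holds with $\Sigma=\{x_0=1,\ q=0\}$. In the situation of condition (b) we have $q(x)<0$ and $B(x)=0$, whence $B[\tau(x)]=-q(x)B[q^\vee]\ge0$. Since $D_\tau=k(k-1)-q\Box$ in degree $k$, the operators $\exp(t\,q\Box)$ with $t\ge0$ preserve stability.

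Consider the harmonic decomposition $p=\sum_{j=0}^mq^jf_j$, where $f_j$ is homogeneous of degree $2m-2j$ and $\Box f_j=0$. For $f$ homogeneous of degree $l$ with $\Box f=0$ one has
\begin{equation}\label{eq:box}
\Box(q^jf)=2j(2j+2l+N-1)\,q^{j-1}f .
\end{equation}
So $q^jf_j$ is multiplied by $\beta_j=2j(4m-2j+N-1)$ under $q\Box$, and
\[
\beta_m-\beta_j=4(m-j)^2+2(m-j)(N-1)>0\qquad\text{for }j<m .
\]
It follows that the constant $f_m$ is the limit, as $t\to+\infty$, of the positive numbers $\exp(-t\beta_m)\bigl(\exp(t\,q\Box)p\bigr)(e)$. Thus $f_m\ge0$. By \eqref{eq:box} again,
\[
\Box^mp=f_m\prod_{j=1}^m2j(2j+N-1)\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c2}]
We may assume $r\ge2$. Restrict the matrix $R$ of $\frac{i}{2\pi}\Theta(E,h)$ to a complex $2m$-plane, and let $\Phi$ be as in Lemma~\ref{lem:dictionary}. Put $H_0=I/\sqrt r$ and $N=r^2-1$, and let $H_1,\dots,H_N$ be an orthonormal basis of the traceless Hermitian matrices for the trace form. Then $\tr(R\wedge R)=\sum_{j=0}^NR(H_j)^{\wedge2}$, so
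\[
2c_2=(\tr R)^{\wedge2}-\tr(R\wedge R)=(r-1)R(H_0)^{\wedge2}-\sum_{j=1}^NR(H_j)^{\wedge2}.
\]
Define $\iota(x)=\sqrt{r-1}\,x_0H_0+\sum_{j\ge1}x_jH_j$. By the Cauchy--Schwarz inequality, every eigenvalue $\eta$ of a traceless Hermitian matrix $H$ satisfies $\eta^2\le\frac{r-1}{r}\tr H^2$. Hence $\iota$ maps the Lorentz cone to positive semidefinite matrices, and $p=\det(\Phi\circ\iota)$ is zero or stable by Example~\ref{ex:det}. Applying $\Box^m$ to $R(\iota(x))^{\wedge2m}/(2m)!=p(x)\,dV$, we get
\[
(2c_2)^{\wedge m}=(\Box^mp)\,dV .
\]
This is non-negative by Proposition~\ref{prop:wave}.
\end{proof}

\section{State of the art, concluding remarks and open questions}\label{sec:final}

\subsection{Comparison with earlier results}
For $\sigma=(2)$, $(2,1)$ and $(3)$, Theorem~\ref{thm:main} gives new proofs of the results of \cite{Gri69,Fag22a,Wan26} recalled in the Introduction. Neither push-forward formul{\ae} nor operator scaling are needed. Formula~\eqref{eq:block} plays the part of the expansion of $c_2$ and $c_3$ in principal minors, which is how \cite{Fag22a,Wan26} pass to higher rank.

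The notions of positivity involved should be kept apart; see \cite[\S\S1 and 3]{Fag22a} for a detailed account. The original wording in \cite{Gri69} asks for Hermitian positivity, and the forms studied in \cite{Gul12,DF22} are even strongly positive. Our theorems concern the weakest of the three notions. We make no claim about the other two, except in the bidegrees $(k,k)$ with $k\in\{1,n-1,n\}$, where all three coincide.

\subsection{Concluding remarks}
Theorem~\ref{thm:algebraic} does not require $p$ to be a determinant, and it has a consequence for symmetric functions. The question whether stability forces Schur positivity is discussed in \cite{Sra26}. In three variables the answer is affirmative in every degree.

\begin{cor}
Let $f\in\R[z_1,z_2,z_3]$ be symmetric and homogeneous, with $f(1,1,1)>0$. Suppose that $f(z)\ne0$ whenever all the $z_j$ have positive imaginary part. Then $f$ is a non-negative combination of Schur functions.
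\end{cor}

\begin{proof}
Let $p(Z)$ be the value of $f$ at the eigenvalues of $Z$. The eigenvalues of a matrix in $\cT$ have positive imaginary part, so $p$ is stable on $\Herm_3$. The integrals in Theorem~\ref{thm:algebraic} are the Schur coefficients of $f$.
\end{proof}

The restriction to size $3$ is essential only in Proposition~\ref{prop:heat}. That proposition does fail in size $4$, at matrices of signature $(2,2)$.

\begin{ex}
For $Z\in\Herm_4$ let $Z'$ and $Z''$ be the two diagonal blocks of size $2$. The quadratic form $B(Z)=\det(Z'+Z'')$ is stable. At $Z_0=\diag(1,1,-1,-1)$ we have $B(Z_0+zI)=4z^2$. Also $(DB)(Z_0)=-4$, since each diagonal block contributes $\gamma_{(1,1)}=-2$. Therefore
\[
\bigl(\exp(-tD)B\bigr)(Z_0+zI)=(4+O(t))\,z^2+O(t)\,z+4t+O(t^2),
\]
and this polynomial in $z$ has non-real roots for small $t>0$.
\end{ex}

\subsection{Open questions}
The example shows the limit of the method, but it is not a counterexample to Griffiths' conjecture. By Theorem~\ref{thm:main} and \cite{Du26}, the first rank in which the conjecture fails lies between $4$ and $9$.

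\begin{quest}
Does Griffiths' conjecture hold in rank $4$?
\end{quest}

The first test is the form $c_4$, which is the only Schur form of degree at most $4$ not covered by Theorem~\ref{thm:main}; see also \cite[Question~6.1]{Che26}. A special case is the product $c_2(E,h)\wedge c_2(E',h')$ for two different bundles of rank $2$.

Finally, Theorem~\ref{thm:c2} suggests the following.

\begin{quest}
Are all the powers of $c_3(E,h)$ positive for Griffiths semipositive bundles of arbitrary rank?
\end{quest}

\end{document}
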